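\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\overline{G}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\ms}{\mathcal{S}}
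\newcommand{\my}{\mathcal{Y}}
\newcommand{\mz}{\mathcal{Z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tpi}{\widetilde{\pi}}

\begin{document}
\title{Non-vanishing of adjoint $L$-functions on $\GL(n)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field, let $n\geq 2$, and let $s_0$ be any point of the critical strip, for instance $s_0=1/2$. We prove that there are infinitely many cuspidal representations of $\GL_n$ over $F$, up to twist, whose complete adjoint $L$-function does not vanish at $s_0$. This comes from an exact formula for a weighted first moment of $\Lambda(s,\pi\times\tpi)$ at principal congruence level. The formula has one term for each partition of $n$, and the terms correspond to Jordan types of pairs formed by a nilpotent matrix and a vector. At the central point it gives an asymptotic formula with a power saving.
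\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Motivations.}
Let $F$ be a number field with ad\`ele ring $\A$ and complete zeta function $\Lambda_F(s)$. A cuspidal automorphic representation $\pi$ of $\GL_n(\A)$, $n\geq2$, has a complete adjoint $L$-function of degree $n^2-1$,
\[\Lambda(s,\pi,\Ad)=\Lambda(s,\pi\times\tpi)/\Lambda_F(s).\]
Its values in the critical strip $0<\re s<1$ occur in two related places.
\begin{enumerate}
\item[(A)] For a cusp form $\xi\in\pi$, the integral of $|\xi|^2$ against the mirabolic Eisenstein series is a multiple of $\Lambda(s,\pi\times\tpi)$. These integrals are among the Weyl sums that govern the distribution of the mass of $\xi$.

\item[(B)] One can integrate the diagonal of an automorphic kernel against the same Eisenstein series. This was done by Zagier \cite{Za} and Jacquet--Zagier \cite{JZ} for $n=2$, and by Flicker \cite{Fl} and Yang \cite{Ya} in higher rank. The spectral side is an average of adjoint $L$-functions. The geometric side is sorted by characteristic polynomials. An irreducible polynomial contributes a Dedekind zeta function, while polynomials with repeated roots, such as $(x-1)^n$, lead to divergent integrals when their conjugacy classes are taken one at a time.
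\end{enumerate}

Many non-vanishing theorems are proved by twisting a fixed representation by characters. This is of no use here, since a twist does not change $\Lambda(s,\pi,\Ad)$. The basic problem is therefore the following.

\begin{que}\label{que}
Given $n$ and a point $s_0$ of the critical strip, in particular $s_0=1/2$, are there infinitely many cuspidal $\pi$ on $\GL_n(\A)$, up to twist, such that $\Lambda(s,\pi,\Ad)$ does not vanish at $s_0$?
\end{que}

For $n=2$ and $F=\Q$ this concerns symmetric square $L$-functions. Kohnen and Sengupta \cite{KS} treated points off the critical line, and Blomer \cite{Bl} and Khan \cite{Kh} obtained a positive proportion of non-zero central values. For general $n$, Yang \cite{Ya} showed that some cuspidal $\pi$ has non-zero central value for $\pi\times\tpi$, under the hypothesis that $F$ has an extension $E$ of degree $n$ with $\zeta_E(1/2)\neq0$. We know of no unconditional result in the literature that gives even one such $\pi$ for every $n$.

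We show that the answer to Question \ref{que} is yes for all $F$, $n$ and $s_0$.

\subsection{Notations \& Conventions.}
Put $G=\GL_n$, $\bG=\PGL_n$, $[\bG]=\bG(F)\backslash\bG(\A)$ and
\[d=n(n-1)/2.\]
Let $U$ be the upper unitriangular group, $\fu$ its Lie algebra, $\mn$ the variety of nilpotent matrices, and $K=\prod_vK_v$ the standard maximal compact subgroup of $G(\A)$. Vectors are rows, with standard basis $e_1,\dots,e_n$. We fix a non-trivial character $\psi$ of $\A/F$ and write $\psi(u)=\psi(\sum u_{i,i+1})$ for $u$ in $U$ or in $\fu$. Vector groups and $U(\A)$ carry Tamagawa measures. We fix a Haar measure on $\A^\times$. On $G(\A)$ we use $dg=\delta(a)^{-1}du\,da\,dk$ for $g=uak$, where $\delta(a)=\prod_{i<j}|a_i/a_j|$. The quotient measure on $\bG(\A)$ is factored so that the image of $K_v$ has volume $1$ for finite $v$.

It is not known in general that $\Lambda(s,\pi,\Ad)$ is holomorphic at the zeros of $\zeta_F$. So ``does not vanish at $s_0$'' means that the order at $s_0$ is $\leq0$. If $\zeta_F(s_0)\neq0$, this says that the value is finite and non-zero. The finite part of $\Lambda(s,\pi,\Ad)$ is written $L(s,\pi,\Ad)$.

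For a partition $\lambda$ of $n$ with conjugate $\lambda'$ put
\[\nu(\lambda)=\sum_i(i-1)\lambda_i,\qquad \kappa_\lambda(s)=s\,\nu(\lambda)+(1-s)\,\nu(\lambda')-d.\]
Thus $\kappa_{(1^n)}(s)=(s-1)d$ and $\kappa_{(n)}(s)=-sd$.

\emph{The family.} Fix a finite place $\fp$ and a supercuspidal representation $\sigma$ of $\bG(F_\fp)$. The letter $\fn$ denotes an integral ideal prime to $\fp$, and $N$ denotes its norm. Let $K_v(\fn)\subset K_v$ be the principal congruence subgroup and put $V(\fn)=|\PGL_n(\mathfrak{o}_F/\fn)|\asymp N^{n^2-1}$. Let $\mf(\fn)$ be the set of cuspidal representations $\pi$ of $\bG(\A)$ which are spherical at the archimedean places, satisfy $\pi_\fp\cong\sigma$, and have
\[m(\pi):=\prod_{v\nmid\fp\infty}\dim\pi_v^{K_v(\fn)}\neq0.\]
Only finitely many Hecke characters of order dividing $n$ are unramified outside $\fp\fn\infty$. Hence $\mf(\fn)$ contains only finitely many twists of each of its members.

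\emph{The weights.} Let $P\subset G(F_\fp)$ be the stabilizer of $e_n$. By the theory of the Kirillov model \cite[\S5]{BZ}, $\sigma$ has a Whittaker function $W_\fp$ of norm one with $W_\fp(1)\neq0$ whose restriction to $P$ is supported in $U(F_\fp)(P\cap K_\fp)$. Fix such a function and an open subgroup $K'\subset K_\fp$ fixing it. Outside Section 3, $\Phi=\otimes\Phi_v$ is the following function on $\A^n$: $\Phi_v$ is the standard Gaussian for $v|\infty$, $\Phi_\fp$ is the indicator function of $e_nK'$, and $\Phi_v$ is the indicator function of $\mathfrak{o}_v^n$ otherwise. For a $K_v$-finite Whittaker function $W_v$ of $\pi_v$ put
\[\Psi_v(W_v,s)=\frac{1}{L(s,\pi_v\times\tpi_v)}\int_{U(F_v)\backslash G(F_v)}|W_v(g)|^2\Phi_v(e_ng)|\det g|^sdg.\]
This extends to an entire function of $s$ \cite{JPSS,Ja}.

For $\pi\in\mf(\fn)$, the vectors that are spherical at infinity, proportional to $W_\fp$ at $\fp$, and $K_v(\fn)$-fixed elsewhere form a space of dimension $m(\pi)$. Take an orthonormal basis $\mathcal{B}(\pi)$ of it made of pure tensors $\otimes W_v$, and set
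\[\omega_\fn(\pi,s)=\sum_{\otimes W_v\in\mathcal{B}(\pi)}\ \prod_v\frac{\Psi_v(W_v,s)}{\Psi_v(W_v,1)}.\]
Almost all factors equal $1$. The proof of Lemma \ref{spec} shows that the denominators are non-zero and that the choice of basis does not matter. So $\omega_\fn(\pi,s)$ is entire, and $\omega_\fn(\pi,1)=m(\pi)$.

Let $\mh$ be the algebra of smooth, compactly supported, bi-$K_\infty$-invariant functions on $\bG(F_\infty)$, with involution $f^*(g)=\overline{f(g^{-1})}$. For $f_\infty\in\mh$, let $h(\pi)$ be its eigenvalue on the spherical vector of $\pi_\infty$. The first moment that we study is
\[\mm(s,\fn)=\sum_{\pi\in\mf(\fn)}h(\pi)\,\omega_\fn(\pi,s)\,\frac{\Lambda(s,\pi\times\tpi)}{\Lambda(1,\pi,\Ad)}.\]
By Lemma \ref{spec} it converges absolutely and locally uniformly for $s\neq0,1$.

\subsection{Results \& Applications.}
The moment can be evaluated with no error term.

\begin{theorem}[See Section 4]\label{main}
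Let $f_\infty\in\mh$. For each partition $\lambda$ of $n$ there is a polynomial $c_\lambda(s,x)$ in $x$, with coefficients meromorphic in $s\in\C$ and independent of $\fn$, such that for all $\fn$ with $N\geq N_0$
\begin{equation}\label{exact}
\mm(s,\fn)=V(\fn)\sum_{\lambda\vdash n}c_\lambda(s,\log N)\,N^{\kappa_\lambda(s)}.
\end{equation}
The number $N_0$ depends on $f_\infty$ only through a compact set containing its support. The coefficients $c_{(n)}$ and $c_{(1^n)}$ do not involve $x$, and for $\re s>0$
\begin{equation}\label{lead}
c_{(1^n)}(s)=C_1C_2^{\,s}\,M_\infty(s)\prod_{j=1}^n\zeta_F^{\fp}(js).
\end{equation}
Here $C_1,C_2$ are positive constants, $\zeta_F^\fp$ is $\zeta_F$ with the Euler factor at $\fp$ removed, and
\[M_\infty(s)=\int_{U(F_\infty)\backslash G(F_\infty)}\Big(\int_{U(F_\infty)}f_\infty(g^{-1}ug)\psi(u)\,du\Big)\Phi_\infty(e_ng)|\det g|^sdg\]
is holomorphic for $\re s>0$.
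\end{theorem}

At the central point the exponents of the row and of the column coincide, and a logarithm appears.

\begin{coro}\label{centre}
Assume $\zeta_F(1/2)\neq0$, as is the case for $F=\Q$. Let $f_\infty=f_1*f_1^*$ with $0\neq f_1\in\mh$. There are constants $A\neq0$ and $B$ such that for $N\geq N_0$
\[\mm(1/2,\fn)=V(\fn)N^{-d/2}\Big(A\log N+B+O_\varepsilon\big(N^{-\frac{n-2}2+\varepsilon}\big)\Big).\]
For $n=2$ the error term is zero.
\end{coro}
\begin{proof}
Put $z=s-1/2$. By Lemma \ref{ineq}, each Laurent coefficient at $z=0$ of a summand in (\ref{exact}) with $\lambda\neq(n),(1^n)$ is $O(N^{-d/2-(n-2)/2+\varepsilon})$. For $n=2$ there is no such summand. The two remaining summands add up to
\[N^{-d/2}\big(c_{(1^n)}(s)N^{zd}+c_{(n)}(s)N^{-zd}\big).\]
The polar coefficients of the bracket are polynomials in $\log N$. Since $\mm(s,\fn)$ is holomorphic at $1/2$, they tend to $0$ as $N\to\infty$, so they vanish.

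By Lemma \ref{local}(ii) we have $M_\infty(1/2)>0$. So the factor $\zeta_F^\fp(2s)$ in (\ref{lead}) gives $c_{(1^n)}$ a simple pole with residue $\alpha\neq0$. Then $c_{(n)}$ has a simple pole with residue $-\alpha$, and the value of the bracket at $z=0$ is $2d\alpha\log N+B$.
\end{proof}

The first application answers Question \ref{que}, even at a fixed level.

\begin{theorem}\label{nonv}
For every $F$, $n\geq2$ and $\sigma$ there is $N_0$ with the following property. If $N\geq N_0$ and $0<\re s_0<1$, then there are infinitely many $\pi\in\mf(\fn)$ such that $\Lambda(s,\pi,\Ad)$ does not vanish at $s_0$.
\end{theorem}

The second application is quantitative in the level, and it concerns the finite part of the $L$-function.

\begin{theorem}\label{count}
Assume $\zeta_F(1/2)\neq0$ and let $\varepsilon>0$. Let $\ms$ be the set of $\pi\in\mf(\fn)$ with Laplace eigenvalue at most $N^\varepsilon$ and $L(1/2,\pi,\Ad)\neq0$. For $N$ large enough,
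\[\sum_{\pi\in\ms}m(\pi)\geq N^{n^2-1-d-\varepsilon}.\]
If moreover $\fn$ is squarefree, then $|\ms|\geq N^{n-1-\varepsilon}$.
\end{theorem}

The proofs start from the integral in (B). At large level only the characteristic polynomial $(x-1)^n$ survives. We view its whole contribution as an equivariant distribution on pairs (nilpotent matrix, vector) over one non-archimedean place. These pairs have finitely many Jordan types, and each type allows at most one rate of growth in the level. No regularization is needed.

Several ingredients come from elsewhere. The orbits of such pairs were classified by Achar--Henderson \cite{AH} and Travkin \cite{Tr}, and Frobenius coordinates enter in a similar way in Wilson's work \cite{Wi}. Studying distributions on a nilpotent cone by scaling is a classical device; see for example \cite{AGRS}. Stratifying a nilpotent fibre by Jordan type and comparing the strata through a quadratic function of the partition is the technique used for dimension bounds by Chaudouard--Laumon \cite{CL} and Yuan \cite{Yu}.

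\section{Jordan types for a nilpotent matrix with a vector.}
In this section $k$ is a non-archimedean local field of characteristic $0$, with residue field of order $q$. The group $G(k)$ acts on the right on $\my=\mn(k)\times k^n$ by
\[(X,x)g=(g^{-1}Xg,\,xg).\]
For integers $a,b\geq0$, let $S(a,b)$ be the cyclic $k[X]$-module with basis $\epsilon_{-a},\dots,\epsilon_b$, where $\epsilon_lX=\epsilon_{l+1}$ and $\epsilon_l=0$ for $l>b$. In a direct sum of such modules, $\epsilon_{i,l}$ denotes the basis of the $i$-th summand. We need the following form of the classification in \cite{AH,Tr}.

\begin{prop}\label{normal}
For $(X,x)\in\my$ there is a decomposition of $k[X]$-modules
\[k^n=S(a_1,b_1)\oplus\cdots\oplus S(a_r,b_r)\oplus V_0\]
with $r\geq0$, $x=\sum_i\epsilon_{i,0}$, $a_1>\cdots>a_r$ and $b_1>\cdots>b_r$. In particular $\my$ has finitely many orbits, and each is stable under $(X,x)\mapsto(tX,x)$ for $t\in k^\times$.
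\end{prop}
\begin{proof}
Choose a decomposition into cyclic modules in which $x$ has as few non-zero components as possible. Let $V_0$ be the sum of the summands where the component of $x$ is zero. A non-zero element of $k[X]/(X^\ell)$ is a unit times a power of $X$. So each other summand can be identified with some $S(a_i,b_i)$ in such a way that the component of $x$ is $\epsilon_{i,0}$.

Suppose $i\neq j$, $a_i\leq a_j$ and $b_i\geq b_j$. Then $\epsilon_{i,l}\mapsto\epsilon_{j,l}$ is a homomorphism. Replacing the $i$-th summand by its graph removes the $j$-th component of $x$, against minimality. Hence the summands can be ordered as claimed. The last statement follows, since rescaling the bases turns $X$ into $tX$ and can be done with $x$ fixed.
\end{proof}

Suppose $V_0=0$. Then the $b_i$ and the $a_i$ are the arm and leg lengths of the diagonal boxes of a partition $\lambda$ of $n$, and we denote the orbit by $\mo_\lambda$. The orbit $\mo_{(n)}$ consists of the pairs with $x$ cyclic, and it is open. With $\ell_i=a_i+b_i+1$, summing over the diagonal hooks gives
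\begin{equation}\label{hooks}
\nu(\lambda)=\sum_i\Big((i-1)\ell_i+\binom{a_i+1}2\Big),\qquad
\nu(\lambda')=\sum_i\Big((i-1)\ell_i+\binom{b_i+1}2\Big).
\end{equation}
For $t\in k^\times$ define $g_t\in G(k)$ by $\epsilon_{i,l}\,g_t=t^l\epsilon_{i,l}$. Then $(X,x)g_t=(tX,x)$.

\begin{lemma}\label{stab}
The stabilizer of $(X,x)\in\mo_\lambda$ is a unipotent group $H=1+\fh$ normalized by $g_t$. We have $\det g_t=t^{\nu(\lambda')-\nu(\lambda)}$, and the map $Y\mapsto g_t^{-1}Yg_t$ on $\fh$ has determinant $t^{d-\nu(\lambda')}$.
\end{lemma}
\begin{proof}
The value of $\det g_t$ follows from (\ref{hooks}). Give $\epsilon_{i,l}$ degree $l$, so that $g_t^{-1}Yg_t=t^eY$ for a linear map $Y$ of degree $e$. The homomorphisms from the $i$-th summand to the $j$-th have as a basis the maps $\epsilon_{i,l}\mapsto\epsilon_{j,l+e}$ with
\[\max(a_i-a_j,\ b_j-b_i)\leq e\leq a_i+b_j.\]
For $i=j$ these degrees add up to $\binom{\ell_i}2$. For $i<j$ there are $\ell_j$ of them in each direction, all positive, and the sum over both directions is $\ell_j(\ell_i-1)$. Hence the degrees of $\End_{k[X]}(k^n)$ add up to
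\[\sum_i\binom{\ell_i}2+\sum_{i<j}\ell_j(\ell_i-1)=d-\sum_j(j-1)\ell_j.\]

Let $\fh$ be the kernel of the graded map $\End_{k[X]}(k^n)\to k^n$, $Y\mapsto xY$. This map is injective in degree $0$. So $\fh$ lies in positive degrees, and the stabilizer is the unipotent group $1+\fh$. The image of the map is spanned by the $\epsilon_{j,l}$ with $l\geq0$, whose degrees add up to $\sum_j\binom{b_j+1}2$. By (\ref{hooks}) the degrees of $\fh$ add up to $d-\nu(\lambda')$.
\end{proof}

For a locally closed invariant subset $\mz\subset\my$, let $\md_s(\mz)$ be the space of linear forms $\mu$ on $C_c^\infty(\mz)$ such that
\[\mu\big(y\mapsto f(yg)\big)=|\det g|^{-s}\mu(f)\qquad\text{for all }g\in G(k).\]
The group $k^\times$ acts on this space by $(D_t\mu)(f)=\mu\big((X,x)\mapsto f(tX,x)\big)$.

\begin{prop}\label{dist}
Let $\re s$ be irrational, let $\mz\subset\my$ be closed and invariant, and let $t\in k^\times$. Then $\md_s(\mz)$ is annihilated by
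\[\prod_{\lambda:\ \mo_\lambda\subset\mz}\big(D_t-|t|^{\kappa_\lambda(s)}\big).\]
\end{prop}
\begin{proof}
We use the basic facts on distributions in \cite[\S1]{BZ}. If $\mz$ is not empty, it contains a relatively open orbit $\mo$. The restriction $\md_s(\mz)\to\md_s(\mo)$ commutes with $D_t$ and has kernel $\md_s(\mz\setminus\mo)$. By induction on the number of orbits it is enough to show that $\md_s(\mo)=0$ when $V_0\neq0$, and that $D_t$ acts on $\md_s(\mo_\lambda)$ by $|t|^{\kappa_\lambda(s)}$.

Write $\mo=H\backslash G(k)$. The space $\md_s(\mo)$ has dimension at most one. It is zero unless $|\det|^s$ agrees on $H$ with the modulus character of $H$, which takes values in $q^\Z$. If $V_0\neq0$, then $H$ contains the element acting by a uniformizer on $V_0$ and trivially on the other summands. On this element $|\det|^s$ has absolute value $q^{-\re s\cdot\dim V_0}\notin q^\Z$. So $\md_s(\mo)=0$.

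For $y\in\mo_\lambda$, the space $\md_s(\mo_\lambda)$ is spanned by $\mu(f)=\int_{H\backslash G(k)}f(yg)|\det g|^sdg$. We have
\[(D_t\mu)(f)=\int_{H\backslash G(k)}f(yg_tg)|\det g|^sdg
=|\det g_t|^{-s}\,\big|\det(Y\mapsto g_tYg_t^{-1}\text{ on }\fh)\big|\,\mu(f).\]
By Lemma \ref{stab} the factor is $|t|^{s(\nu(\lambda)-\nu(\lambda'))+\nu(\lambda')-d}=|t|^{\kappa_\lambda(s)}$.
\end{proof}

The next lemma compares the exponents of the different types.

\begin{lemma}\label{ineq}
If $\lambda\neq(n),(1^n)$, then $n\geq3$ and $\nu(\lambda)+\nu(\lambda')\leq d-(n-2)$. Hence for $1/2\leq\re s<1$ we have
\[\re\kappa_\lambda(s)\leq\re\kappa_{(1^n)}(s)-(n-2)\re s.\]
\end{lemma}
\begin{proof}
The number $d-\nu(\lambda)-\nu(\lambda')$ counts the pairs of boxes of $\lambda$ that share neither a row nor a column. The diagram contains the boxes $(1,2)$ and $(2,1)$. Pair each box $(1,j)$, $j\geq3$, with $(2,1)$. Pair each box $(i,1)$, $i\geq2$, with $(1,2)$. Pair each box $(i,j)$, $i,j\geq2$, with $(1,1)$. This gives $n-2$ distinct pairs of the required kind. The second inequality follows because $0<1-\re s\leq\re s$.
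\end{proof}

\section{The case of nilpotent theta series.}
In this section we prove the analogue of Theorem \ref{main} on the Lie algebra. Here $\Phi=\otimes\Phi_v$ is any factorizable Schwartz--Bruhat function on $\A^n$. The mirabolic Eisenstein series is defined for $\re s>1$ by
\[E(g,\Phi,s)=|\det g|^s\int_{F^\times\backslash\A^\times}\sum_{0\neq x\in F^n}\Phi(zxg)|z|^{ns}d^\times z.\]
By Poisson summation \cite[\S4]{JS}, for $|\det g|=1$ it equals
\begin{multline}\label{eis}
\int_{|z|\geq1}\sum_{x\neq0}\Phi(zxg)|z|^{ns}d^\times z+\int_{|z|\geq1}\sum_{x\neq0}\widehat\Phi(zx\,{}^{\top}\!g^{-1})|z|^{n(1-s)}d^\times z\\
+c\Big(\frac{\widehat\Phi(0)}{s-1}-\frac{\Phi(0)}s\Big),
\end{multline}
where $c>0$. So it is holomorphic for $s\neq0,1$, it has moderate growth on $[\bG]$ locally uniformly in $s$, and
\begin{equation}\label{fe}
E(g,\Phi,s)=E({}^{\top}\!g^{-1},\widehat\Phi,1-s).
\end{equation}

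Let $\mc$ be the set of factorizable $\phi=\otimes\phi_v\in C_c^\infty(\Mat_n(\A))$ such that
\begin{equation}\label{cusp}
\int_{\fr}\phi_\fp(Y+R)\,dR=0
\end{equation}
whenever $\fq\subset\Mat_n(F_\fp)$ is a proper parabolic subalgebra with nilradical $\fr$, and $Y\in\fq$ is nilpotent. The set $\mc$ is stable under conjugation by $G(\A)$. It is also stable under $\phi\mapsto\phi^\top$ and $\phi\mapsto\phi^t$, where $\phi^\top(X)=\phi({}^\top\!X)$ and $\phi^t(X)=\phi(tX)$ for $t\in\A^\times$. For $\phi\in\mc$ define
\[\theta_\phi(g)=\sum_{X\in\mn(F)}\phi(g^{-1}Xg),\qquad J_s(\phi,\Phi)=\int_{[\bG]}\theta_\phi(g)E(g,\Phi,s)\,dg.\]
Let $X_0$ be the nilpotent matrix with $e_iX_0=e_{i+1}$ for $i<n$ and $e_nX_0=0$. For $\re s>1$ put
\begin{align*}
I_s(\phi,\Phi)&=\int_{G(\A)}\phi(g^{-1}X_0g)\Phi(e_1g)|\det g|^sdg,\\
M_s(\phi,\Phi)&=\int_{U(\A)\backslash G(\A)}\Big(\int_{\fu(\A)}\phi(g^{-1}Xg)\psi(X)\,dX\Big)\Phi(e_ng)|\det g|^sdg.
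\end{align*}

\begin{prop}\label{theta}
Let $\phi\in\mc$. There are polynomials $b_\lambda(s,x)$ in $x$, with coefficients meromorphic in $s$, such that for all $t\in\A^\times$
\[J_s(\phi^t,\Phi)=\sum_{\lambda\vdash n}b_\lambda(s,\log|t|)\,|t|^{\kappa_\lambda(s)}.\]
Moreover $b_{(n)}=I_s(\phi,\Phi)$ and $b_{(1^n)}=M_s(\phi,\Phi)$.
\end{prop}

We first establish the convergence of the three integrals. Embed $\R_{>0}$ diagonally at the archimedean places, normalized so that $a\in\R_{>0}$ has id\`ele norm $a$. By reduction theory there is a compact set $\Omega$ of elements of $G(\A)$ with $|\det|=1$ such that every $g\in[\bG]$ has a representative
\[a\omega,\qquad a=\operatorname{diag}(a_1,\dots,a_n),\quad a_1\geq\cdots\geq a_n>0,\quad\prod a_i=1,\quad\omega\in\Omega.\]
We choose such representatives measurably and put $\rho=\rho(g)=\max_ia_i/a_{i+1}$.

\begin{lemma}\label{decay}
Let $\phi\in\mc$, $c>0$ and $A\geq0$. Uniformly for $|t|\geq c$ and $g\in[\bG]$,
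\[\theta_{\phi^t}(g)\ll\rho^{2n^3}\min\big(1,|t|/\rho\big)^A.\]
In particular $J_s(\phi^t,\Phi)$ is holomorphic in $s\neq0,1$ and continuous in $t\in F^\times\backslash\A^\times$.
\end{lemma}
\begin{proof}
The function $\theta_{\phi^t}$ depends only on the class of $t$ modulo $F^\times$. So we may write $t=\tau t_0$ with $\tau=|t|\in\R_{>0}$ and $t_0$ in a fixed compact set. The functions $X\mapsto\phi(t_0\omega^{-1}X\omega)$ lie in $\mc$ and form a bounded subset of $C_c^\infty(\Mat_n(\A))$. It is therefore enough to bound $\sum_X\phi(\tau a^{-1}Xa)$ uniformly for $\phi$ in such a subset.

The map $X\mapsto\tau a^{-1}Xa$ multiplies the $(i,j)$ entry by $\tau a_j/a_i$. Hence the number of $X\in\Mat_n(F)$ that it sends into a fixed compact set is
\[\ll\prod_{i,j}\max\big(1,a_i/(\tau a_j)\big)\ll\rho^{n^3}.\]
This proves the bound if $\rho\leq\tau$ or if $\rho$ is bounded.

Now let $\rho=a_l/a_{l+1}\geq\tau$ be large. The entries with $i>l\geq j$ are multiplied by at least $c\rho$, so they vanish for every $X$ that contributes. Thus $X=Y+R$, where $Y$ is block diagonal of type $(l,n-l)$ and $R$ lies in the upper right block $\fr(F)$. Such a matrix is nilpotent if and only if $Y$ is.

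For each of the $O(\rho^{n^3})$ nilpotent $Y$ that contribute, apply Poisson summation in $R$. The Jacobian is $O(\rho^{n^3})$, and the zero frequency vanishes by (\ref{cusp}). The remaining terms are values of a Schwartz--Bruhat function, taken from a bounded set, at non-zero rational points whose coordinates are dilated by $a_i/(\tau a_j)\geq\rho/\tau$. Their sum is $O((\tau/\rho)^A)$.
\end{proof}

\begin{lemma}\label{tate}
The integrals $I_s$ and $M_s$ converge for $\re s>1$, the first one absolutely, and continue meromorphically to $\C$. They have the following properties.
\begin{enumerate}
\item[(i)] $I_s(\phi^t,\Phi)=|t|^{-sd}I_s(\phi,\Phi)$.
\item[(ii)] $M_s(\phi,\Phi)=I_{1-s}(\phi^\top,\widehat\Phi)$.
\item[(iii)] $M_s$ is a product of local integrals $M_{s,v}(\phi_v,\Phi_v)$. For $\re s>0$ these converge, are holomorphic in $s$, and are continuous in $\phi_v$ for the Schwartz topology. They satisfy $M_{s,v}(\phi_v^t,\Phi_v)=|t|_v^{(s-1)d}M_{s,v}(\phi_v,\Phi_v)$.
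\item[(iv)] If $\phi_v$ and $\Phi_v$ are the indicator functions of $\Mat_n(\mathfrak{o}_v)$ and $\mathfrak{o}_v^n$, then $M_{s,v}=c_v(c'_v)^{s}\prod_{j=1}^n\zeta_v(js)$, where $c_v,c'_v>0$ are equal to $1$ for almost all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y=(y_1,\dots,y_{n-1})$ let $X(y)$ be the matrix with superdiagonal $y$ and no other non-zero entries. For $k\in K$ put
\[\phi_k(y)=\int_{[\fu,\fu](\A)}\phi\big(k^{-1}(X(y)+R)k\big)dR,\qquad\Phi_k(y_n)=\int_{\A^{n-1}}\Phi\big((y_n,x')k\big)dx'.\]

The map $u\mapsto(u^{-1}X_0u,e_1u)$ is an isomorphism of varieties
\[U\to(X_0+[\fu,\fu])\times(e_1+\langle e_2,\dots,e_n\rangle).\]
Its inverse sends $(X,x)$ to the matrix with rows $x,xX,\dots,xX^{n-1}$. The Jacobian is a constant in $F^\times$, so the map preserves Tamagawa measures. In $I_s$ write $g=uak$ and integrate over $u$. Including the factor $\delta(a)^{-1}$, the integrand becomes
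\[|a_n|\,|\det a|^{s-1}\,\phi_k(a_2/a_1,\dots,a_n/a_{n-1})\,\Phi_k(a_1).\]
Therefore
\begin{equation}\label{Itate}
I_s=\int_K\int_{(\A^\times)^n}\phi_k(y)\Phi_k(y_n)\,|y_n|^{1-n(1-s)}\prod_{i<n}|y_i|^{1-(n-i)(1-s)}\,d^\times y\,dk.
\end{equation}
In $M_s$ write $g=ak$, and put $y_i=a_i/a_{i+1}$ for $i<n$ and $y_n=a_n$. This gives
\begin{equation}\label{Mtate}
M_s=\int_K\int_{(\A^\times)^n}\widehat{\phi_k}(y)\,\Phi(y_ne_nk)\prod_{i\leq n}|y_i|^{is}\,d^\times y\,dk,
\end{equation}
where the exponent $is$ is the product of the index $i$ and $s$.

Tate's integral $Z(f,s)=\int_{\A^\times}f(y)|y|^sd^\times y$ converges absolutely for $\re s>1$. It extends to a meromorphic family of tempered distributions with $Z(f,s)=Z(\widehat f,1-s)$ \cite{Ta}. The inner integrals in (\ref{Itate}) and (\ref{Mtate}) are tensor products of $n$ such distributions. This gives the convergence and the continuation. For the absolute convergence of $I_s$, apply the same computation to non-negative majorants of $\phi$ and $\Phi$. Statement (i) is read off from (\ref{Itate}), and (iii) and (iv) from the local form of (\ref{Mtate}).

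For (ii), let $w$ be the antidiagonal permutation matrix and put $k'=w\,{}^\top\!k^{-1}$. Then
\[(\phi^\top)_k(y_1,\dots,y_{n-1})=\phi_{k'}(y_{n-1},\dots,y_1),\]
and $(\widehat\Phi)_k$ is the Fourier transform of $y_n\mapsto\Phi(y_ne_nk')$. The map $k\mapsto k'$ preserves $dk$. So Tate's functional equation, applied in each variable, turns (\ref{Itate}) for $I_{1-s}(\phi^\top,\widehat\Phi)$ into (\ref{Mtate}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{theta}]
\emph{Step 1: difference equations.} Assume first that $\re s$ is irrational. Let $v\neq\fp$ be a finite place and fix the data outside $v$. Then $J_s$ is bilinear in $(\phi_v,\Phi_v)$ and sees only the restriction of $\phi_v$ to $\mn(F_v)$. So it defines a distribution on $\my=\mn(F_v)\times F_v^n$. Right translation on $[\bG]$ shows that this distribution lies in $\md_s(\my)$.

Put $j(t)=J_s(\phi^t,\Phi)$. This is a continuous function on $C_F=F^\times\backslash\A^\times$. Let $D_z$ denote translation by $z$. By Proposition \ref{dist},
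\begin{equation}\label{diff}
\prod_{\lambda\vdash n}\big(D_z-|z|^{\kappa_\lambda(s)}\big)j=0\qquad\text{for all }z\in F_v^\times\text{ and all finite }v\neq\fp.
\end{equation}

\emph{Step 2: solving the equations.} Since $\re s$ is irrational, two exponents $\kappa_\lambda(s)$ have the same real part only if they are the same function of $s$. Fix a uniformizer $\varpi$ at one finite place $v\neq\fp$. Write $j=\sum_\kappa j_\kappa$, where $\kappa$ runs over the distinct exponents and
\[(D_\varpi-|\varpi|^\kappa)^{p_\kappa}j_\kappa=0.\]
Here $p_\kappa$ is the number of partitions with exponent $\kappa$. Each $j_\kappa$ is a linear combination of translates of $j$, so it also satisfies (\ref{diff}). It can be written uniquely as
\[j_\kappa(t)=|t|^\kappa\sum_{0\leq l<p_\kappa}(\log|t|)^lu_l(t),\]
with $u_l$ continuous on the compact group $C_F/\varpi^\Z$.

Let $\chi$ be a character of this compact group. Replacing each $u_l$ by its $\chi$-component commutes with translations. So it produces a solution of (\ref{diff}) of the form $|t|^\kappa\chi(t)Q(\log|t|)$, with $Q$ a polynomial. Suppose $Q\neq0$. Looking at its leading coefficient, we see that for every $z$ as in (\ref{diff}) there is $\lambda$ with $\chi(z)|z|^\kappa=|z|^{\kappa_\lambda(s)}$. Comparing absolute values gives $|z|=1$ or $\kappa_\lambda=\kappa$. In both cases $\chi(z)=1$. By weak approximation at $\fp$ and at the archimedean places, these $z$ generate a dense subgroup of $C_F$. So $\chi=1$.

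Hence all $u_l$ are constant, and the formula of the proposition holds for $\re s$ irrational. When several partitions have the same exponent, we assign the whole coefficient to one of them. The exponents of $(n)$ and $(1^n)$ occur only once, so $b_{(n)}$ and $b_{(1^n)}$ are constant in $x$.

Let $p$ be the number of partitions of $n$. The coefficients of the $b_\lambda$ are obtained from the values of $j$ at $\log|t|=0,1,\dots,p-1$ by inverting a confluent Vandermonde matrix in the numbers $\exp\kappa(s)$. Its determinant is entire in $s$ and not identically zero. So the coefficients extend meromorphically to $\C$, and the formula holds for all $s$ by continuation.

\emph{Step 3: the row.} Let $\re s>1$ be irrational, and fix again the data outside $v$. The integral $I_s$ also defines an element of $\md_s(\my)$. Suppose that $\phi_v\otimes\Phi_v$ is supported in the open orbit $\mo_{(n)}$. Then only pairs with $x$ cyclic for $X$ contribute to
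\[J_s=\int_{G(F)\backslash G(\A)}\ \sum_{X\in\mn(F)}\ \sum_{0\neq x\in F^n}\phi(g^{-1}Xg)\Phi(xg)|\det g|^sdg.\]
These pairs form the single free $G(F)$-orbit of $(X_0,e_1)$. Since $I_s$ converges absolutely, we may unfold and get $J_s=I_s$.

Such products $\phi_v\otimes\Phi_v$ span $C_c^\infty(\mo_{(n)})$. Therefore $J_s-I_s\in\md_s(\my\setminus\mo_{(n)})$. By Proposition \ref{dist}, for arbitrary data the function $t\mapsto(J_s-I_s)(\phi^t,\Phi)$ is annihilated by $\prod_{\lambda\neq(n)}(D_\varpi-|\varpi|^{\kappa_\lambda(s)})$. So it has no term in $|t|^{-sd}$. By Lemma \ref{tate}(i), this means $b_{(n)}=I_s(\phi,\Phi)$.

\emph{Step 4: the column.} We have $\theta_\phi({}^\top\!g^{-1})=\theta_{\phi^\top}(g)$. With (\ref{fe}) this gives
\[J_s(\phi^t,\Phi)=J_{1-s}\big((\phi^\top)^t,\widehat\Phi\big).\]
Since $\kappa_\lambda(1-s)=\kappa_{\lambda'}(s)$, Step 3 yields $b_{(1^n)}=I_{1-s}(\phi^\top,\widehat\Phi)$. This is $M_s(\phi,\Phi)$ by Lemma \ref{tate}(ii).
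\end{proof}

\section{Proof of the main theorems.}
We return to the function $\Phi$ of the introduction. Given $f_\infty\in\mh$ and $\fn$, define $f=\otimes f_v\in C_c^\infty(\bG(\A))$ as follows. At $\fp$ put
\[f_\fp(g)=\deg(\sigma)\,\langle W_\fp,\sigma(g)W_\fp\rangle,\]
where $\deg(\sigma)$ is the formal degree. By Schur orthogonality $f_\fp=f_\fp*f_\fp^*$. Also $f_\fp$ acts on $\sigma$ as the projection onto $W_\fp$, and by zero on the other irreducible unitary representations. At a finite place $v\neq\fp$, let $f_v$ be the indicator function of the image of $K_v(\fn)$, divided by its volume. Put
\[K_f(g)=\sum_{\gamma\in\bG(F)}f(g^{-1}\gamma g),\qquad k_\pi(g)=\sum_{\xi\in\mathcal{B}(\pi)}|\xi(g)|^2.\]

\begin{lemma}\label{spec}
We have $K_f=\sum_{\pi\in\mf(\fn)}h(\pi)k_\pi$, and $\sum_\pi|h(\pi)|k_\pi$ is rapidly decreasing. There is a constant $C>0$, independent of $\pi$ and $\fn$, such that
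\begin{equation}\label{period}
\int_{[\bG]}k_\pi(g)E(g,\Phi,s)\,dg=C\,\omega_\fn(\pi,s)\frac{\Lambda(s,\pi\times\tpi)}{\Lambda(1,\pi,\Ad)}.
\end{equation}
Hence the series $\mm(s,\fn)$ converges absolutely and locally uniformly for $s\neq0,1$, and
\[C\,\mm(s,\fn)=\int_{[\bG]}K_f(g)E(g,\Phi,s)\,dg.\]
\end{lemma}
\begin{proof}
Since $f_\fp$ is a supercuspidal matrix coefficient, the convolution operator $R(f)$ maps $L^2([\bG])$ into the cuspidal subspace, which has multiplicity one. On $\pi\in\mf(\fn)$ it is $h(\pi)$ times the projection onto the span of $\mathcal{B}(\pi)$. On the other cuspidal representations it is zero.

For $f'\in C_c^\infty(\bG(\A))$ and cuspidal $\xi$, one has $R(f')\xi(g)\ll_{f',A}\rho(g)^{-A}\|\xi\|_2$ for every $A$ \cite{Go}. By Bessel's inequality, $\sum_\xi|R(f')\xi(g)|^2$ is rapidly decreasing when $\xi$ runs over an orthonormal basis of the cuspidal subspace. By \cite{DM}, $f$ is a finite sum of convolutions of two functions in $C_c^\infty(\bG(\A))$. The first assertion now follows from Parseval's identity and the Cauchy--Schwarz inequality.

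For $\xi=\otimes W_v\in\mathcal{B}(\pi)$, Rankin--Selberg unfolding \cite[\S4]{JS} shows that $\int|\xi|^2E(g,\Phi,s)\,dg$ is a constant multiple of $\Lambda(s,\pi\times\tpi)\prod_v\Psi_v(W_v,s)$. The function $\Lambda(s,\pi\times\tpi)$ is holomorphic except for simple poles at $0$ and $1$ \cite{JS,MW}. By (\ref{eis}) the integral has residue $c\,\widehat\Phi(0)>0$ at $s=1$. Hence $\prod_v\Psi_v(W_v,1)\neq0$, and comparing residues determines the constant. Summing over $\xi$ gives (\ref{period}) with $C=c\,\widehat\Phi(0)/\operatorname{Res}_{s=1}\Lambda_F(s)$.
\end{proof}

The map $X\mapsto1+X$ is a closed immersion of $\mn$ into $\bG$. So we can choose smooth compactly supported functions $\phi_\infty$ on $\Mat_n(F_\infty)$ and $\phi_\fp$ on $\Mat_n(F_\fp)$ which agree with $f_\infty(1+X)$ and $f_\fp(1+X)$ for nilpotent $X$. At the other places let $\phi_v$ be the indicator function of $\Mat_n(\mathfrak{o}_v)$. Nothing in Section 3 uses a factorization among the archimedean places, so we may treat them as a single factor.

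In (\ref{cusp}), the set $1+Y+\fr$ is the coset $(1+Y)(1+\fr)$ of a unipotent radical, and $f_\fp$ has integral zero over it. Thus $\phi=\otimes\phi_v$ lies in $\mc$. It does not depend on $\fn$. Let $t_\fn$ be an id\`ele whose component at $v|\fn$ generates $\fn^{-1}\mathfrak{o}_v$ and whose other components are $1$. Then $|t_\fn|=N$.

\begin{lemma}\label{unip}
There is $N_0$, depending on $f_\infty$ only through a compact set containing its support, such that $K_f=V(\fn)\,\theta_{\phi^{t_\fn}}$ for $N\geq N_0$.
\end{lemma}
\begin{proof}
The support of $f$ lies in a compact set independent of $\fn$. Suppose $f(g^{-1}\gamma g)\neq0$. The characteristic polynomial of $\Ad\gamma$ on $\Mat_n(F)$ has its coefficients in $F$ and in a fixed compact subset of $\A$. So it belongs to a fixed finite set. It is also congruent to $(x-1)^{n^2}$ modulo $\fn$. For large $N$ it must therefore equal $(x-1)^{n^2}$. Then all eigenvalues of a lift of $\gamma$ to $G(F)$ are equal to its trace divided by $n$. Hence $\gamma$ is the image of $1+X$ for a unique $X\in\mn(F)$.

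Let $v\neq\fp$ be finite and let $X\in\mn(F_v)$. If $z(1+X)\in K_v(\fn)$ for a scalar $z$, then its eigenvalue $z$ is a unit congruent to $1$ modulo $\fn$. So $f_v(1+X)\neq0$ if and only if $X\in\fn\Mat_n(\mathfrak{o}_v)$. The lemma follows.
\end{proof}

\begin{lemma}\label{local}
\begin{enumerate}
\item[(i)] $M_{s,\fp}(\phi_\fp,\Phi_\fp)$ is a positive constant.
\item[(ii)] If $f_\infty=f_1*f_1^*$ with $0\neq f_1\in\mh$, then $M_\infty(s)>0$ for real $s>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work over $F_\fp$ or over $F_\infty$, and let $f_1$ be any test function on $\bG$. Put
\[B(g)=\int_U(f_1*f_1^*)(g^{-1}ug)\psi(u)\,du,\qquad F_g(y)=\int_Uf_1(g^{-1}uy)\psi(u)\,du.\]
Let $W$ be a Whittaker function of a generic representation $\pi$. Unfolding gives
\[B(g)=\int_{U\backslash\bG}|F_g(y)|^2dy,\qquad\int_{U\backslash\bG}F_g(y)W(y)\,dy=(\pi(f_1)W)(g).\]
So $B$ is continuous and non-negative. It is not identically zero as soon as $f_1$ acts non-trivially on some generic representation.

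A non-zero element of $\mh$ acts non-trivially on some tempered spherical representation, and these are generic. Since $\Phi_\infty>0$, this proves (ii).

For (i) take $f_1=f_\fp$. By uniqueness of the Whittaker functional, the form $(W,W')\mapsto\int_U\langle W,\sigma(u)W'\rangle\psi(u)\,du$ is a multiple of $W(1)\overline{W'(1)}$. Hence $B(g)=c'|W_\fp(g)|^2$, and $c'>0$ by the above. By the choice of $W_\fp$ and $\Phi_\fp$, the function $|W_\fp(g)|^2\Phi_\fp(e_ng)$ is non-zero at $g=1$ and is supported where $|\det g|=1$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{spec} and \ref{unip}, for $N\geq N_0$ we have
\begin{equation}\label{link}
C\,\mm(s,\fn)=V(\fn)\,J_s(\phi^{t_\fn},\Phi).
\end{equation}
Proposition \ref{theta} gives (\ref{exact}) with $c_\lambda=b_\lambda/C$. Formula (\ref{lead}) follows from $b_{(1^n)}=M_s(\phi,\Phi)$, Lemma \ref{tate}(iii),(iv) and Lemma \ref{local}(i).
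\end{proof}

\begin{proof}[Proof of Theorem \ref{nonv}]
By the functional equations of $\Lambda(s,\pi\times\tpi)$ and $\Lambda_F(s)$, we may assume $1/2\leq\re s_0<1$.

For $v|\infty$ and $g\in G(F_v)$ put
\[Q_v(g)=\tr(g\,{}^\top\!\bar g)\,\det(g\,{}^\top\!\bar g)^{-1/n}-n.\]
This is a smooth, non-negative, proper, bi-$K_v$-invariant function on $\bG(F_v)$. On the symmetric space it vanishes only at the base point, near which it is comparable to the squared distance. For nilpotent $X$ we have $\tr X=0$ and $\det(1+X)=1$. Hence $Q_v(1+X)=\|X\|^2$, the square of the Hilbert--Schmidt norm.

For $\phi_v(X)=\exp(-\|X\|^2)$, the local form of (\ref{Mtate}) is a product of exponentials and gamma functions, so $M_{s_0,v}\neq0$. By Lemma \ref{tate}(iii) this remains true after truncating the Gaussian far enough out and then rescaling. So there is $\beta_v\in C_c^\infty(\R)$, vanishing on $(1,\infty)$, such that $M_{s_0,v}\neq0$ for $\phi_v(X)=\beta_v(\|X\|^2)$. Let $\phi\in\mc$ have these archimedean components and the same finite components as before.

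Put $m=\ord_{s_0}\zeta_F$. The function $\zeta_F$ has no zero with real part $\geq1$. So by Lemma \ref{tate} and Lemma \ref{local}(i),
\begin{equation}\label{order}
\ord_{s_0}b_{(1^n)}=\begin{cases}m,&\text{if }s_0\neq1/2,\\ m-1,&\text{if }s_0=1/2.\end{cases}
\end{equation}

For $T\geq1$ take $f_\infty(g)=\prod_{v|\infty}\beta_v(T^2Q_v(g_v))$, and write $h_T$ and $\mm_T$ for the corresponding $h$ and $\mm$. These functions are all supported where every $Q_v\leq1$. So one $N_0$ serves for all $T$ and all $s_0$. Fix $\fn$ with $N\geq N_0$. For nilpotent $X$ we have $f_\infty(1+X)=\phi_\infty(TX)$, with $T$ acting by ordinary multiplication at each archimedean place. By (\ref{link}) and Proposition \ref{theta},
\begin{equation}\label{Tform}
C\,\mm_T(s,\fn)=V(\fn)\sum_\lambda b_\lambda(s,\log\tau)\,\tau^{\kappa_\lambda(s)},\qquad\tau=NT^{[F:\Q]}.
\end{equation}
The symmetric space at $v$ has dimension $[F_v:\R]d+n-1$, and $f_\infty$ is supported within distance $O(1/T)$ of the base point. Hence $|h_T(\pi)|\leq\|f_\infty\|_1\ll\tau^{-d}$.

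Suppose that $\Lambda(s,\pi,\Ad)$ vanishes at $s_0$ for all but finitely many $\pi\in\mf(\fn)$. For those $\pi$, the function $\Lambda(s,\pi\times\tpi)$ has order greater than $m$ at $s_0$. So only finitely many $\pi$ contribute to the Laurent coefficients of order $\leq m$ of $\mm_T(s,\fn)$ at $s_0$. These coefficients are therefore $O(\tau^{-d})$ as $T\to\infty$.

By (\ref{Tform}), each of them is a finite linear combination of functions $\tau^a(\log\tau)^l$. In such a combination that is $O(\tau^{-d})$, all terms with $\re a>-d$ vanish. We apply this to $a=(s_0-1)d$. It shows that the sum of the terms of (\ref{Tform}) with $\kappa_\lambda(s_0)=(s_0-1)d$ has order greater than $m$ at $s_0$, for every $\tau$.

If $s_0\neq1/2$, Lemma \ref{ineq} shows that the only such term is $\lambda=(1^n)$. This contradicts (\ref{order}). If $s_0=1/2$, the terms are $\lambda=(1^n)$ and $\lambda=(n)$. With $z=s-1/2$ we get
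\[b_{(1^n)}(s)\,\tau^{2zd}+b_{(n)}(s)=O(z^{m+1})\qquad\text{for every }\tau.\]
Subtracting these relations for two values of $\tau$ gives $\ord_{1/2}b_{(1^n)}\geq m$. This again contradicts (\ref{order}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $v|\infty$ and let $\pi_v$ be the spherical component of a cuspidal representation, with parameters $\mu_1,\dots,\mu_n$. Then $|\re\mu_i|<1/2$ \cite{JS}. So $L(s,\pi_v\times\tpi_v)$ has a pole at $1/2$ only if
\[\prod_{i\neq j}(1/2+\mu_i-\mu_j)=0.\]
The left side is a symmetric polynomial, hence the eigenvalue of an invariant differential operator. Apply these operators, for all $v|\infty$, to a non-zero element of $\mh$. This gives $0\neq f_1\in\mh$, and we take $f_\infty=f_1*f_1^*$. Then $h$ is bounded and non-negative, and
\begin{equation}\label{finite}
h(\pi)\Lambda(1/2,\pi\times\tpi)\neq0\quad\Longrightarrow\quad L(1/2,\pi,\Ad)\neq0.
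\end{equation}

Let $\eta>0$ be small compared with $\varepsilon$, and let $\Delta(\pi)$ be the Laplace eigenvalue of $\pi$. By Lemmas \ref{unip} and \ref{decay}, $K_f\ll N^{n^2+2n^3}$ on $[\bG]$. The same holds when $f_1$ is replaced by $\Delta^Af_1$, which does not enlarge the support. Integrating over $[\bG]$ gives $\sum_\pi\Delta(\pi)^{2A}h(\pi)m(\pi)\ll_AN^{n^2+2n^3}$. For large $A$ we obtain
\begin{equation}\label{tail}
\sum_{\Delta(\pi)>N^\varepsilon}h(\pi)m(\pi)\ll1.
\end{equation}

By Corollary \ref{centre}, (\ref{period}) and (\ref{finite}), for large $N$ we have
\[N^{n^2-1-d/2}\ll\sum_{\pi:\ L(1/2,\pi,\Ad)\neq0}h(\pi)\int_{[\bG]}k_\pi(g)\,|E(g,\Phi,1/2)|\,dg.\]
On the region $\rho>N^{1+\eta}$ we bound the sum of the $h(\pi)k_\pi$ by $K_f$. By Lemma \ref{decay} this region contributes $O(1)$. On the rest of $[\bG]$, Lemma \ref{ebound} below gives $E(g,\Phi,1/2)\ll N^{d/2+d\eta}$. Using (\ref{tail}) we get
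\[N^{n^2-1-d/2}\ll N^{d/2+d\eta}\Big(1+\sum_{\pi\in\ms}m(\pi)\Big).\]
This proves the first assertion, with exponent $n^2-1-d-d\eta$ up to a constant.

Let $\fn$ be squarefree and let $v|\fn$ have residue field $\mathbb{F}_q$. The representation $\pi_v$ is a subquotient of a representation induced from a depth zero supercuspidal representation of a Levi subgroup $\prod_j\GL_{n_j}$. A depth zero supercuspidal representation of $\GL_{n_j}(F_v)$ has $\prod_{0<i<n_j}(q^i-1)$ independent vectors fixed by the first congruence subgroup. It follows that $\dim\pi_v^{K_v(\fn)}$ is at most the number of complete flags in $\mathbb{F}_q^n$, which is at most $2^nq^d$. Hence $m(\pi)\ll N^{d+\eta}$. Since $n^2-1-2d=n-1$, the second assertion follows.
\end{proof}

\begin{lemma}\label{ebound}
We have $E(g,\Phi,1/2)\ll\rho^{d/2}(1+\log\rho)$ on $[\bG]$.
\end{lemma}
\begin{proof}
Let $g=a\omega$ and $R=\rho^{(n-1)/2}$. Since $\prod a_i=1$, we have $R^{-1}\leq a_i\leq R$ for all $i$. Let $|z|=y\geq1$ and put $\Theta=\sum_{x\neq0}|\Phi(zxg)|$. If $y\geq R$, then $\Theta\ll(R/y)^n$ by the rapid decay of $\Phi$. If $y\leq R$, then
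\[\Theta\ll\prod_i\max\big(1,(ya_i)^{-1}\big)=y^{-n}\prod_i\max(1,ya_i).\]
One of these two products has at most $n/2$ factors different from $1$. The factors of the first are at most $R/y$, and those of the second are at most $yR$. In both cases $\Theta\ll(R/y)^{n/2}$.

So the first integral in (\ref{eis}) at $s=1/2$ is $O(R^{n/2}(1+\log R))$. The second one is treated in the same way, with $a_i^{-1}$ in place of $a_i$. Finally $R^{n/2}=\rho^{d/2}$.
\end{proof}

\begin{rem}
The supercuspidal component is used to remove the continuous spectrum, so forms of level one are not covered. Theorem \ref{count} gives a power of the level, not a positive proportion of the family. For $n=2$ and $F=\Q$, the results of \cite{Bl,Kh} are stronger in this respect.
\end{rem}

\end{document}
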